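\documentclass[12pt, oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
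\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\NO}{\operatorname{NO}}
\newcommand{\an}{\operatorname{an}}

\title{Toric degenerations of Fano pairs and seeds of the intrinsic mirror}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Fano variety of dimension $n$, and $D$ an anticanonical divisor whose complement is a smooth log Calabi-Yau variety with maximal boundary. We prove that $(X,D)$ has a test configuration whose central fibre is a toric pair if and only if its intrinsic mirror has a seed, i.e.\ $n$ theta functions in which every theta function is a Laurent polynomial with non-negative coefficients. The fan polytopes of the toric varieties which occur are exactly the Newton polytopes of the superpotential in these seeds. No cluster structure, rationality or form of the Fock-Goncharov conjecture is assumed. Moreover, we read off from the mirror which valuations give such degenerations, and compute their Newton-Okounkov bodies. Finally, we show that a divisorial log canonical place of $(X,D)$ gives a special test configuration exactly when all powers of its theta function are theta functions.
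\end{abstract}
\maketitle

\section{Introduction}

A basic expectation of mirror symmetry is that toric degenerations of a Fano variety $X$ correspond to Laurent polynomials mirror to $X$, the central fibre being the toric variety whose fan is spanned by the Newton polytope. The classification programme of \cite{CCGGK} rests on this expectation. One passes from a degeneration to a Laurent polynomial by counting discs. The opposite passage asks us to produce functions on $X$ out of enumerative information, and to our knowledge it has been carried out only for cluster varieties, for surfaces and in explicit examples. In this paper, we prove both directions for test configurations of an arbitrary Fano variety with maximal anticanonical boundary.

More precisely, we work over $\CC$, and call $(X,D)$ a \emph{maximal Fano pair} if $X$ is a klt Fano variety of dimension $n$, $D\in|-K_X|$ is reduced, $(X,D)$ is log canonical, $U=X\setminus D$ is smooth, and the essential skeleton $B$ of $U$ has dimension $n$. A log resolution gives $B$ the structure of a cone complex $\Sigma$. The intrinsic mirror of $U$ is the spectrum of an algebra
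\[R=\bigoplus_{p\in B(\NN)}\CC\,\vartheta_p,\]
in which we have set all curve class parameters to $1$. We use the construction of Keel, White and Yu \cite{KWY}, and return to that of Gross and Siebert \cite{GS} in the last section. The components $D_i$ of $D$ are integral points of $B$, and the superpotential is $W=\sum_i\vartheta_{D_i}$. For smooth $X$, Johnston \cite[Theorem 1.1]{Joh25} proved that the $\vartheta_0$ coefficients of the powers of $W$ are the regularized quantum periods of $X$.

\begin{definition}\label{maindef}
\begin{enumerate}
\item A toric degeneration of $(X,D)$ is a normal projective $\Gm$-equivariant family $\cX\to\Aff^1$, equal to $X\times\Gm$ over $\Gm$, such that the closure $\cD$ of $D\times\Gm$ is $\QQ$-Cartier and ample, the central fibre $X_0$ is a normal toric variety, and $\cD|_{X_0}$ is its toric boundary. Its fan polytope is the convex hull of the primitive ray generators of the fan of $X_0$.
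\item A seed of $R$ is a set of $n$ theta functions in which every theta function is a Laurent polynomial with non-negative coefficients.
\item A convex cone $\sigma$ contained in a cone of $\Sigma$ is additive if $\vartheta_p\vartheta_q=\vartheta_{p+q}$ for all integral points $p,q\in\sigma$.
\end{enumerate}
\end{definition}

Our main result says that these three notions occur together:

\begin{theorem}\label{mthm1}
For a maximal Fano pair $(X,D)$, the following are equivalent:
\begin{enumerate}
\item $(X,D)$ has a toric degeneration.
\item $R$ has a seed.
\item $B$ contains an additive cone of dimension $n$.
\end{enumerate}
Up to lattice isomorphism, the fan polytopes of the toric degenerations of $(X,D)$ are exactly the Newton polytopes of $W$ in the seeds of $R$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For cluster varieties, toric degenerations were attached to seeds by Gross, Hacking, Keel and Kontsevich \cite{GHKK}. Their relation to superpotentials and Newton-Okounkov bodies was found for Grassmannians by Rietsch and Williams \cite{RW}, and extended in \cite{BCMN} and \cite{Joh25}. These results start from a theta basis of $\cO(U)$ itself, which is why they assume the Fock-Goncharov conjecture, or work where it is known. In Theorem \ref{mthm1} no functions on $U$ are given in advance, and $U$ need not be rational.
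\item In symplectic geometry, a toric degeneration gives a monotone Lagrangian torus. Its disc potential has the expected Newton polytope by Galkin and Mikhalkin \cite{GM}, following \cite{NNU}, and the expected periods by Tonkonog \cite{Ton}. Section \ref{sec:seeds} is an algebraic counterpart of these results. The main content of Theorem \ref{mthm1} is the converse.
\end{enumerate}
\end{remark}

The boundary can be removed from the statement:

\begin{corollary}\label{mcor}
A smooth Fano variety $X$ has a special test configuration with toric central fibre if and only if there is a maximal Fano pair $(X,D)$ whose mirror has a seed.
\end{corollary}

The mirror also tells us where the degenerations are. Call $v\in B$ \emph{generic} if it has rational rank $n$ as a valuation of $\CC(U)$. Such a $v$ assigns to each non-zero function $g$ a leading exponent $m_v(g)$ in a lattice $M\cong\ZZ^n$, and so defines a Newton-Okounkov body $\NO_v(D)\subset M_\RR$ containing $0=m_v(1)$. We write $N$ for the dual lattice, and $P^\vee=\{m\mid\langle u,m\rangle\ge-1\text{ for all }u\in P\}$ for $P\subset N_\RR$.

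\begin{theorem}\label{mthm2}
For generic $v\in B$, the origin is an interior point of $\NO_v(D)$ if and only if $v$ is an interior point of an additive cone of dimension $n$. In this case:
\begin{enumerate}
\item For every integral point $p$ on a ray close to $v$, we have $R[\vartheta_p^{-1}]=\CC[N]$. Theta functions are Laurent polynomials with coefficients in $\NN$, and the $\vartheta_0$ coefficient of an element of $R$ is its constant term. In particular, $W$ is a Laurent polynomial mirror of $X$ when $X$ is smooth.
\item Every such $p$ induces a toric degeneration whose fan polytope is the Newton polytope $P$ of $W$.
\item $m_v(H^0(X,kD)\setminus0)=kP^\vee\cap M$ for all $k\ge0$. In particular, $\NO_v(D)=P^\vee$.
\end{enumerate}
\end{theorem}

Which valuations give well-behaved degenerations is a central question in K-stability, see \cite{LXZ,XZ}. The answer is already intricate for $\PP^2$ with a nodal cubic \cite[Section 6]{LXZ}, and Liu \cite{Liu} has shown that it depends only on $U$. For divisorial valuations the mirror gives a complete answer, whether or not the central fibre is toric:

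\begin{theorem}\label{mthm3}
A primitive point $p\in B(\NN)$ induces a special test configuration of $X$ if and only if $\vartheta_p^k=\vartheta_{kp}$ for all $k\ge1$.
\end{theorem}

To pass from the mirror to a degeneration, we try to construct functions on $U$ with prescribed leading exponents by running a minimal model program. If the attempt fails, some log canonical place of the resulting model is in the wrong position. The divisor extracting a suitable such place is covered by rational curves, which can be chosen to avoid singularities by a recent theorem of Z.~Xu \cite{ZXu}. We glue one of them to a curve in $U$ and smooth the union. This produces more curves than additivity allows.

\subsection{Future work}
The degenerations in Definition \ref{maindef} are isotrivial away from the central fibre. We prove nothing about toric degenerations in which $X$ moves in moduli, such as the degeneration of cubic surfaces to $xyz=w^3$. One expects these to correspond to more general torus charts of the mirror family, whose coordinates are not regular functions. It would also be interesting to know whether positivity can be dropped from the definition of a seed.

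\section{Birational and tropical preliminaries}\label{sec:prelim}

From now on $(X,D)$ is a maximal Fano pair, and $\omega$ is a volume form with $\ddiv\omega=-D$. The log discrepancy of a prime divisor $E$ over $X$ is $\ord_E\omega+1$. Fix a log resolution $X'\to X$, an isomorphism over $U$, such that $D'=X'\setminus U$ is the support of an effective ample divisor $H$ and all intersections of components $D'_i$ of $D'$ are connected. The components along which $\omega$ has a pole span the complex $\Sigma$. We view the points of $B=|\Sigma|$ as monomial valuations of $\CC(U)$; the non-zero ones are the log canonical (lc) places of $(X,D)$. Every maximal cone of $\Sigma$ has dimension $n$ by \cite[Theorem 4.40]{Kol13}. For $g\in\CC(U)^\times$, the function $w\mapsto w(g)$ is continuous and piecewise linear on $B$. If $g\in\cO(U)$, it is concave on each cone of $\Sigma$.

A maximal cone $\tau\subset N_\RR$ corresponds to a point $o\in X'$, at which $D'$ is given by the product of local coordinates $y_1,\ldots,y_n$. There $\omega$ is a unit times $d\log y=\bigwedge_id\log y_i$. A function $g\in\cO(U)$ has an expansion $\sum_{m\in M}c_my^m$, and for $w$ in the interior of $\tau$ we write $\ini_w(g)\in\CC[M]$ for the sum of the terms minimizing $\langle w,m\rangle$. We put $T=\Spec\CC[M]$. If $v\in\tau$ is generic, then $\ini_v(g)$ is a multiple of the monomial $y^{m_v(g)}$, and the number of values of $m_v$ on a finite dimensional space of functions is its dimension. The body $\NO_v(D)$ is the closure of $\bigcup_k\frac1km_v(H^0(X,kD)\setminus0)$.

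\begin{definition}
A generic point $v\in B$ is toric if $m_v(\cO(U)\setminus0)=M$.
\end{definition}

The monoid $m_v(\cO(U)\setminus0)$ always generates $M$ as a group. Hence $v$ is toric if and only if this monoid spans $M_\RR$ as a cone, i.e.\ if and only if the origin is interior to $\NO_v(D)$.

Next we recall the test configurations attached to integral points of $B$. We write $s$ for the coordinate on $\Aff^1$.

\begin{lemma}\label{tc}
For $b\in B(\NN)$, the algebra $\bigoplus_{k\ge0}\bigoplus_{j\in\ZZ}s^{-j}\{g\in H^0(X,kD)\mid b(g)\ge j\}$ is finitely generated. Its Proj is a normal test configuration $\cX_b$ with integral central fibre $X_0$, on which the closure $\cD$ of $D\times\Gm$ is $\QQ$-Cartier and ample, with complement
\[\cU=\Spec\bigoplus_{j\in\ZZ}s^{-j}\{g\in\cO(U)\mid b(g)\ge j\}.\]
The pair $(\cX_b,\cD+X_0)$ is log canonical, its lc places form $B\times\RR_{\ge0}$, and the lc places of $(\cX_b,X_0)$ are those among them whose centre meets $\cU$.
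\end{lemma}

\begin{proof}
Finite generation is \cite[Theorem A.2]{BLX}, and $\cD$ is the divisor of the section $1$. The form $\omega\wedge d\log s$ has divisor $-\cD-X_0$, so it computes the log discrepancies of $(\cX_b,\cD+X_0)$. The last claim holds because $\cD$ is effective and $\QQ$-Cartier.
\end{proof}

A test configuration $\cX$ with $-K_\cX$ ample is \emph{special} if $(\cX,X_0)$ is plt. Then $X_0$ is normal, and
\begin{equation}\label{basechange}
H^0(\cX,-kK_\cX)/s=H^0(X_0,-kK_{X_0})\quad\text{for all }k\ge0,
\end{equation}
by \cite[Corollary 5.25]{KM} and Kawamata-Viehweg vanishing.

By a \emph{model} we mean a normal projective $\QQ$-factorial variety $Y$ of Fano type, birational to $X$, each of whose prime divisors is a divisor on $X$ or an lc place. Then $D_Y=-\ddiv\omega$ is reduced and $(Y,D_Y)$ is log canonical. Outside a subset of codimension $2$, the pair $(Y,D_Y)$ is an open subset of a toric blowup of $(X',D')$. By \cite[Corollaries 1.4.3 and 1.3.2]{BCHM}, any finite set of divisorial lc places can be extracted by a model $Y\to X$. Moreover, we may run the (relative) minimal model program for any divisor on a model, the output is again a model, and nef divisors are semiample.

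Let $V$ be an open subset of a model and $E=D_Y\cap V$. We say a primitive point $q\in B(\NN)$, whose centre $Z\subset V$ has codimension at least $2$, is \emph{plt over $V$} if the following holds near the generic point of $Z$: there is a projective birational morphism $V^q\to V$ whose only exceptional divisor is the divisor $E_q$ of $q$, such that $-E_q$ is relatively ample and $(V^q,E_q)$ is plt.

\begin{lemma}\label{plt}
Every lc centre $Z$ of $(V,E)$ of codimension at least $2$ is the centre of a point which is plt over $V$.
\end{lemma}

\begin{proof}
This is the usual tie breaking, cf.\ \cite[Lemma 1]{CXu}. Shrink $V$ so that all lc centres contain $Z$. Take a log resolution $\nu$ of $E$ and the ideal $I_Z$, and an effective exceptional divisor $A$ with $-A$ relatively very ample. Put $\mathfrak a=I_Z^k\cdot\nu_*\cO(-A)$. For $k\gg0$ and after perturbing $A$, the minimum $c$ of $q(E)/q(\mathfrak a)$ over the lc places which are divisors on the resolution is attained only once, at a place $q$ with centre $Z$. For small $\epsilon>0$, this $q$ is the only lc place of the log canonical triple $(V,(1-\epsilon)E,\mathfrak a^{\epsilon c})$. Its extraction by \cite[Corollary 1.4.3]{BCHM} has the required properties.
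\end{proof}

\subsection{Log free curves}

For a pair $(Y,D_Y)$ we write $T^{\log}=T_Y(-\log D_Y)$ on the snc locus. A \emph{log free curve} is a non-constant map $f$ from $\PP^1$ to the snc locus, with image not in $D_Y$, such that $f^*T^{\log}$ is trivial. All of our deformation arguments are instances of the following lemma.

\begin{lemma}\label{lift}
Let $K\supset\CC$ be an algebraically closed field, and $\cC$ a formal prestable curve of genus $0$ over $K[[s]]$ with special fibre $\cC_0$ and effective Cartier divisors $\Delta_1,\ldots,\Delta_l$. Let $\mathfrak Y$ be a smooth formal Deligne-Mumford stack over $K[[s]]$, not necessarily separated, with a relative snc divisor $\mathfrak D_1+\cdots+\mathfrak D_l$. Suppose $f_0:\cC_0\to\mathfrak Y$ has $f_0^*T^{\log}$ trivial, and $f_0^*\cO(\mathfrak D_i)\cong\cO(\Delta_i)|_{\cC_0}$ as line bundles with section. Then $f_0$ extends to $f:\cC\to\mathfrak Y$ with $f^*\mathfrak D_i=\Delta_i$. We may also prescribe $f$ along one section of the smooth locus of $\cC$ disjoint from the $\Delta_i$.
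\end{lemma}

\begin{proof}
The divisors define morphisms from $\cC$ and $\mathfrak Y$ to $\mathcal A=[\Aff^1/\Gm]^l$. The projection $\cC\times_{\mathcal A}\mathfrak Y\to\cC$ is smooth with relative tangent bundle $T^{\log}$, and $f_0$ gives a section over $\cC_0$. At each order, the obstruction to extending it with prescribed value at a point $x$ lies in $H^1(\cC_0,f_0^*T^{\log}(-x))=0$.
\end{proof}

In the same way, let $f$ be a log free curve with contact points $t_1,\ldots,t_k\in\Aff^1$. Then the scheme of maps with the same contact orders is \'etale at $f$ over $\Aff^k\times Y$, via $(t_1,\ldots,t_k,f(\infty))$, and evaluation at any point is a smooth map to the corresponding stratum. In particular, if $f$ meets $D_Y$ only at smooth points, a general deformation of $f$ avoids any given subset of codimension $2$.

Given non-zero $p_1,\ldots,p_k\in B(\NN)$, a \emph{curve of type} $\mathbf p=(p_1,\ldots,p_k)$ is a map $f:\PP^1\to X'$, with distinct points $t_j\in\Aff^1$, such that $f^*D_i'=\sum_jp_j(D_i')\,t_j$ for all $i$. The naive count $\eta(\mathbf p)$ of \cite{KY} is the number of such curves for which $(t_1,\ldots,t_k,f(\infty))$ is a given geometric generic point of $\Aff^k\times U$. By translation invariance we may also take $t_1=0$. For the curves being counted, $f^*T^{\log}$ has degree $0$ and is generically generated by global sections, so they are log free. Hence on a toric blowup where $p_j$ has a divisorial centre, $f(t_j)$ lies over the generic point of that divisor. Conversely, one log free curve of type $\mathbf p$ is enough to give $\eta(\mathbf p)>0$.

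\section{The intrinsic mirror of a maximal Fano pair}

We write $\vartheta_p\vartheta_q=\sum_rN_{p,q}^r\vartheta_r$, where $N_{p,q}^r$ is the structure constant of \cite{KWY} summed over all curve classes. The following theorem collects the properties of $R$ that we use. When $U$ contains a dense torus, they go back to \cite{KY}.

\begin{theorem}[\cite{KWY}]\label{kwy}
The numbers $N_{p,q}^r$ are non-negative integers, and define a commutative associative algebra $R$ with unit $\vartheta_0$. Moreover:
\begin{enumerate}
\item $R$ is finitely generated and normal of dimension $n$.
\item If $N_{p,q}^r\ne0$, then $r(g)\ge p(g)+q(g)$ for all $g\in\cO(U)$.
\item The degrees $\deg\vartheta_p=p(H)$ filter $R$, with associated graded ring the Stanley-Reisner ring of $\Sigma$. In particular, $N_{p,q}^{p+q}=1$ if $p$ and $q$ lie in a common cone.
\item The $\vartheta_0$ coefficient of $\vartheta_{p_1}\cdots\vartheta_{p_k}$ is $\eta(p_1,\ldots,p_k)$.
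\end{enumerate}
\end{theorem}

By (3), $R$ has no non-trivial idempotents, so by (1) it is a domain.

In Section \ref{sec:seeds} we also need the definition of $N_{p,q}^r$ for $p,q\ne0$ and $r$ in the interior of a maximal cone $\tau$, which we recall from the introduction of \cite{KWY}. Analytifications are taken over the trivially valued field $\CC$. For a subset $\cG$ of the interior of $\tau$, let $U_\cG\subset U^{\an}$ be the set of points with centre $o$ and $(\val y_1,\ldots,\val y_n)\in\cG$. The coordinates $y_i$ identify $U_\cG$ with a domain in $T^{\an}$. Take for $\cG$ a general full dimensional polytope close to the ray through $r$, and let $T_{-r}\supset T$ be the toric variety of the ray through $-r$.

A \emph{capped disc} over a complete valued field consists of a point $t_0\in\Aff^1$ with $|t_0|>1$ and two maps, both written $f$. The first takes $\{|t|\le|t_0|\}$ to $X'^{\an}$ and meets $D'$ only at $t=0$ and $t=1$, with contact orders $p$ and $q$. The second takes $\{|t|\ge|t_0|\}$ to $T_{-r}^{\an}$ and meets the boundary only at $\infty$, with contact order $-r$. Both take the circle $|t|=|t_0|$ into $U_\cG$, and they agree there. Then $N_{p,q}^r$ is the number of capped discs with $(t_0,f(t_0))$ fixed, provided that the coordinates $t_0,y_1,\ldots,y_n$ of this point define a monomial valuation. The number does not depend on the choices.

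\section{Seeds from toric degenerations}\label{sec:seeds}

We begin by passing from a degeneration to a valuation.

\begin{lemma}\label{degtoval}
If $(X,D)$ has a toric degeneration with fan polytope $P$, then there is a toric point $v\in B$ with $\NO_v(D)\cong P^\vee$ under an isomorphism of lattices.
\end{lemma}

\begin{proof}
Let $M_0$ be the character lattice of $X_0$, with basis of characters $z_1,\ldots,z_n$. For a unique $c\in\ZZ$, the relative form $s^c\omega$ restricts to a non-zero form on $X_0$. This restriction has divisor $-\cD|_{X_0}$, so it is a multiple of $d\log z$. The group $\Gm$ acts on the torus $X_0\setminus\cD$ by translations, hence preserves $d\log z$, and so $c=0$. Therefore $X_0$ is a pole of $\omega\wedge d\log s$, and $\ord_{X_0}$ restricts to a valuation $b\in B(\NN)$.

Choose $k$ sufficiently divisible, so that $\bigoplus_jH^0(X_0,-jkK_{X_0})$ is generated in degree one. Characters are $\Gm$-eigenfunctions, so they lift equivariantly. Thus there are $g_i\in\cO(U)$, and $h_m\in H^0(X,kD)$ for $m\in kP^\vee\cap M_0$, which restrict to $z_i$ and $z^m$ after multiplication by powers of $s$. The function $\rho=(\bigwedge_id\log g_i)/\omega$ restricts to a constant $\rho_0\ne0$ on $X_0$. So $b$ is positive on $\rho-\rho_0$ and on each $h_m/g^m-1$. The same holds for a generic $v\in B$ close to $b$.

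Define $\iota:M_0\to M$ by $\iota(m)=m_v(g^m)$. Expanding in the coordinates $y$, we see that $\det\iota=0$ would force $v(\rho)>0$. So $\iota$ is injective. Since $m_v(h_m)=\iota(m)$, the set $m_v(H^0(X,jkD)\setminus0)$ contains $\iota(jkP^\vee\cap M_0)$ for every $j$, and the two sets are equal because they have the same size. Taking the union over $j$ gives $m_v(\cO(U)\setminus0)=\iota(M_0)$. Hence $\iota$ is an isomorphism, $v$ is toric, and $\NO_v(D)=\iota(P^\vee)$.
\end{proof}

A toric point gives a torus chart of the mirror:

\begin{proposition}\label{chart}
Let $v\in\tau$ be toric. There is an open convex cone $\sigma\subset\tau$ containing $v$ such that:
\begin{enumerate}
\item $\sigma$ is additive.
\item For every integral $p\in\sigma$, the assignment $\vartheta_q\mapsto x^q$, $q\in\sigma$, extends to an isomorphism $R[\vartheta_p^{-1}]\cong\CC[N]$. Under it, all theta functions have coefficients in $\NN$.
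\item If $x^u$ occurs in $\vartheta_q$, then $\langle u,m_v(g)\rangle\ge q(g)$ for all non-zero $g\in\cO(U)$.
\item The constant term of $\vartheta_q$ vanishes for $q\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose an affine neighbourhood $V$ of $o$ in $X'$ on which the $y_i$ define the components of $D'$. Choose generators $f_1,\ldots,f_l$ of $\cO(V)$ which vanish at $o$ and include the $y_i$. Write each $f_j$ as a ratio of elements of $\cO(U)$, and let $S$ be the set of all numerators and denominators. Note that $m_v(S)$ generates $M$. As $v$ is toric, for each $a\in S$ there is $a^*\in\cO(U)$ with $\ini_v(a^*)=\ini_v(a)^{-1}$. Let $\sigma$ be an open convex cone containing $v$ on which $\ini_w(a)$ and $\ini_w(a^*)$ are independent of $w$. Then $w(aa^*-1)>0$ for all $w\in\sigma$.

(1) Let $p,q\in\sigma$ and $N_{p,q}^r\ne0$. By Theorem \ref{kwy}(2) we have $r(aa^*-1)>0$, so $r(a)+r(a^*)=0$. We also have $r(a)\ge(p+q)(a)$ and $r(a^*)\ge-(p+q)(a)$. Hence $r$ and $p+q$ agree on $S$, and so on the $f_j$. Thus $r$ has centre $o$ and the same coordinates as $p+q$. So $r=p+q$, and the coefficient is $1$ by Theorem \ref{kwy}(3).

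(2) Let $q\in B(\NN)$ be arbitrary, and suppose $N_{kp,q}^r\ne0$ with $k\gg0$. Again $r(aa^*-1)>0$, and the same argument bounds $|r(f_j)-kp(f_j)|$ independently of $k$. As $p(f_j)>0$, the point $r$ has centre $o$, and it lies in $\sigma$ because $r-kp$ is bounded. So $\vartheta_p^k\vartheta_q$ is an $\NN$-linear combination of the $x^r$ with $r\in\sigma$, which proves (2). Since $R$ is a domain, the inclusion $R\subset\CC[N]$ does not depend on $p$.

(3) Choose an integral $p\in\sigma$, large and on a ray close to $v$, such that $\ini_w(g)=\ini_v(g)$ for $w=p$ and $w=p+u$, and such that all exponents of $x^p\vartheta_q$ lie in $\sigma$. Then $N_{p,q}^{p+u}\ne0$, and we apply Theorem \ref{kwy}(2).

(4) Otherwise $N_{q,p}^p\ne0$ for some $p\in\sigma$, and there is a capped disc $f$ with $\cG\subset\sigma$. Let $\zeta_\varrho$ be the Gauss point of the circle $|t|=\varrho$, for $0<\varrho\le|t_0|$; we enlarge the field so that all of these points have type $2$. Suppose $f(\zeta_\varrho)\in U_\sigma$. Then $\val(y\circ f)$ has a slope in $N$ along each direction at $\zeta_\varrho$, and these slopes sum to zero. If $u$ is the slope into an open disc contained in $\{|t|\le\varrho\}$, then $\langle u,m_v(a)\rangle$ is the degree of the divisor of $a\circ f$ on that disc, and similarly for $a^*$. If the disc contains neither $0$ nor $1$, both degrees are non-negative, so $u=0$. If it contains $1$ but not $0$, the degrees are at least $p(a)$ and $-p(a)$, so $u=p$.

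At $\varrho=|t_0|$ we have $f(\zeta_\varrho)\in U_\sigma$, and the slope towards $\infty$ is $-p$. So as $\varrho$ decreases, $\val(y\circ f)(\zeta_\varrho)$ moves with slope $p$ until $\varrho=1$ and is constant afterwards, for as long as $f(\zeta_\varrho)$ stays in $U_\sigma$. It therefore stays in a compact segment $J\subset\sigma$. Since $U_J$ is compact and $U_\sigma$ is open, $f(\zeta_\varrho)\in U_J$ for all $\varrho$. Then no function on $U$ has a pole at $t=0$, which contradicts $q\ne0$ because $U$ is affine.
\end{proof}

We now identify the Newton polytope of $W$ in this chart.

\begin{proposition}\label{polytope}
With $v$ and $\sigma$ as above, let $P\subset N_\RR$ be the Newton polytope of $W$. For every integral $b\in\sigma$, the test configuration $\cX_b$ is a toric degeneration with fan polytope $P$. Moreover, $m_v(H^0(X,kD)\setminus0)=kP^\vee\cap M$ for all $k\ge0$.
\end{proposition}

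\begin{proof}
The map $\ini_b$ embeds the associated graded ring of $\cO(U)$ in $\CC[M]$. The image contains $y^{\pm m_v(a)}$ for $a\in S$, so it is all of $\CC[M]$. Thus $\cU\to\Aff^1$ is smooth with central fibre $T$. By Lemma \ref{tc}, $\cX_b$ is special, so $X_0$ is normal. The form $\omega$ restricts to a multiple of $d\log y$, with divisor $-\cD|_{X_0}$. Hence $\cD|_{X_0}$ is reduced and its components define toric valuations. As it is ample, $\cX_b$ is a toric degeneration. Let $P_b$ be its fan polytope. By \eqref{basechange},
\begin{equation}\label{ehrhart}
h^0(X,kD)=\#(kP_b^\vee\cap M)\quad\text{for all }k\ge0.
\end{equation}

We have $P_{b'}=P_b$ whenever the ray of $b'$ is close to that of $b$. Indeed, for divisible $k$ the vertex monomials of $kP_b^\vee$ are the $b$-initial forms of sections of $kD$. They are also their $b'$-initial forms, so $P_b^\vee\subset P_{b'}^\vee$, and equality follows from \eqref{ehrhart}.

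We claim that $P_b\subset P$. Let $u$ be a vertex of $P_b$, and put $q=jb$ and $r=u+q$ with $j\gg0$. It suffices to show that $N_{D_i,q}^r\ne0$ for some component $D_i$ of $D$, since then $x^u$ occurs in $\vartheta_{D_i}$. Choose $\cG$ close to the ray through $r$ and suitable for all $i$. By the previous paragraph we may change $b$, keeping $q$, $r$ and $P_b$, so that $\lambda b$ lies in the interior of $\cG$ for some $\lambda>0$. At a general point of the toric divisor $D_u\subset X_0$, the family $\cX_b\to\Aff^1$ is smooth, and $\cD$ is smooth and transverse to $X_0$. Let $D_i$ be the component of $D$ whose closure contains $D_u$.

Let $K$ be the algebraic closure of $\CC(c_1,\ldots,c_n)$, and give $K((s))$ the valuation with $\val s=\lambda$. The coordinates $s^{-b_i}y_i$ identify the completion of $\cU$ along $s=0$ with the formal torus $\widehat T$, since they do so modulo $s$. We glue three smooth formal schemes over $K[[s]]$ along $\widehat T$. They are the formal toric varieties $\widehat T_q$ and $\widehat T_{-r}$, and the completion of $\cX_b$ along the union of $T$ and a small dense open subset of $D_u$. The curve
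\[t\mapsto c\cdot t^u(t-1)^q\]
in the special fibre is log free, with contact orders $u$, $q$ and $-r$ at $0$, $1$ and $\infty$. By Lemma \ref{lift}, it extends over $K[[s]]$ with the same contact orders. Let $f$ be the generic fibre of the extension.

Choose $t_0$ with $\val t_0=-\epsilon$ small and irrational. For $|t|>1$ we have $y_i\circ f=s^{b_i}c_it^{r_i}(1+\delta_i)$ with $|\delta_i|<1$. So $f$ takes the annulus $1<|t|\le|t_0|$ into $U_\cG$, and $(t_0,f(t_0))$ defines a monomial valuation because the $c_i$ are algebraically independent. Since $\lambda b+\RR_{\ge0}q\subset\sigma$, the generic fibre of $\widehat T_q$ maps to $X'^{\an}$. Finally, on $|t|<1$ the map $f$ meets $D$ once, transversally, at a point of $D_i$ over which $X'\to X$ is an isomorphism. Thus $f$ is a capped disc, and the claim follows.

By Proposition \ref{chart}(3) and the claim, we have
\[m_v(H^0(X,kD)\setminus0)\subset kP^\vee\cap M\subset kP_b^\vee\cap M.\]
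The outer sets have the same size by \eqref{ehrhart}, so all three are equal for every $k$. In particular $P^\vee=P_b^\vee$, and hence $P=P_b$.
\end{proof}

\section{Toric degenerations from seeds}\label{sec:main}

We now turn to the converse. The first step is formal.

\begin{lemma}\label{seedadd}
Given a seed $x_1,\ldots,x_n$, there is an additive cone of dimension $n$ whose theta functions are multiples of monomials $x^k$ with $k\in\NN^n$.
\end{lemma}

\begin{proof}
The $x_i$ are algebraically independent because $\dim R=n$. Each monomial $x^k$ with $k\in\NN^n$ is a non-negative combination of theta functions, all of which have non-negative coefficients. So $x^k$ is a multiple of a single theta function $\vartheta_{r(k)}$. The map $r$ is injective. By Theorem \ref{kwy}(3), for each maximal cone $\tau$ the set $r^{-1}(\tau)$ is a submonoid of $\NN^n$ on which $r$ is additive. These submonoids cover $\NN^n$, so one of them has rank $n$. Let $Q\subset\tau$ be its image.

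Pick $p_0=r(k_0)\in Q$ with all coordinates of $k_0$ positive. For an integral point $p\in\tau$ and $j\gg0$, the product $\vartheta_p\vartheta_{jp_0}$ is a polynomial in the $x_i$, and its theta expansion contains $\vartheta_{p+jp_0}$. Hence $p+jp_0\in Q$, so $Q$ generates $N$ as a group. It follows that $Q$ contains all lattice points in a translate of some $n$-dimensional cone, and in particular contains a basis of $N$. The cone on this basis is additive, again by Theorem \ref{kwy}(3).
\end{proof}

Our supply of rational curves comes from the following theorem, conjectured by Keel and McKernan. See \cite{CT} for another proof and \cite{JLR} for earlier results.

\begin{theorem}[{\cite[Theorem 1.1]{ZXu}}]\label{km}
The smooth locus of a klt Fano variety of positive dimension contains a free rational curve.
\end{theorem}

We need a logarithmic version, in which the contact points may be placed anywhere on $\PP^1$. Part (3) is close to the results of \cite{CT} on Campana curves.

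\begin{lemma}\label{free}
Let $(Y,D_Y)$ be a projective log canonical pair, with $Y$ of Fano type and of positive dimension, $D_Y$ reduced and $K_Y+D_Y\sim0$. In each case below there is a log free curve, avoiding any given subset of codimension $2$, with the stated property.
\begin{enumerate}
\item If $Y$ is $\QQ$-factorial and $Y\to Z$ is a Mori fibre space, the curve lies in a general fibre and is transverse to $D_Y$.
\item For a given component $E$ of $D_Y$, the curve meets $E$ and is transverse to $D_Y$.
\item If $D_Y$ is the support of an effective ample divisor, all contact orders of the curve are divisible by a given integer $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $F$ be a general fibre and $D_F=D_Y|_F$. Then $F$ is a klt Fano variety, and $T_Y^{\log}|_F$ is an extension of a trivial bundle by $T_F^{\log}$. So it suffices to treat $(F,D_F)$. The affine variety $F^\circ=F\setminus D_F$ is klt with trivial canonical divisor, hence canonical. A resolution of $F^\circ$ therefore carries a non-zero volume form with logarithmic poles at infinity. So no non-constant map $\Aff^1\to F^\circ$ passes through a very general point $x$.

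By Theorem \ref{km} there are free curves $f$ with $f(\infty)=x$, avoiding a given subset of codimension $2$ and transverse to $D_F$. They form a smooth variety $\mathcal M$ of dimension $d=D_F\cdot f$. Let $\pi_f$ be the monic polynomial of degree $d$ vanishing on $f^{-1}(D_F)$. We claim that $f\mapsto\pi_f$ has finite fibres.

Embed $F^\circ$ in affine space with $x$ at the origin. For a fixed $l\gg0$, the coordinates of $f$ have the form $P_i/\pi_f^l$ with $\deg P_i<ld$. Let $\mathcal H$ be the affine scheme of all tuples $(\pi,P_1,P_2,\ldots)$ of this shape for which the $P_i/\pi^l$ satisfy the equations of $F^\circ$. Rescaling $t$ grades $\cO(\mathcal H)$ positively. A point of $\mathcal H$ with $\pi=t^d$ is a map $\PP^1\setminus0\to F^\circ$ through $x$, so it has all $P_i=0$. By the graded Nakayama lemma, $\pi:\mathcal H\to\Aff^d$ is finite. This proves the claim, as $\mathcal M$ injects into $\mathcal H$.

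The kernel of the differential of $f\mapsto\pi_f$ is $H^0(\PP^1,f^*T^{\log}(-1))$, which therefore vanishes for general $f$. Since $f^*T^{\log}$ has degree $0$, it is trivial.

(2) Pass to a small $\QQ$-factorialization and run the $(-E)$-MMP. It does not contract $E$, and ends with a Mori fibre space on which $E$ is relatively ample. Apply (1), avoiding the locus where the inverse birational map is not an open embedding.

(3) Let $\sum_jh_jD_j$ be an ample Cartier divisor with support $D_Y$. Dividing it by $e\prod_jh_j$ gives an ample $\QQ$-divisor $L=\sum_jD_j/e_j$ with $e\mid e_j$. Consider the projective cone
\[C=\Proj\Big(\bigoplus_{k\ge0}H^0(Y,\lfloor kL\rfloor)z_1^k\Big)[z_0],\]
and let $D_C=\{z_0z_1=0\}$. Then $C\setminus D_C=(Y\setminus D_Y)\times\Gm$, with coordinate $z=z_1/z_0$ on the second factor. The components of $D_C$ are the divisor at infinity and the cones over the $D_j$. The valuation of the cone over $D_j$ is monomial, with value $e_j$ on a local equation of $D_j$ and value $1$ on $z$. So if $\ddiv\omega_Y=-D_Y$, then $\omega_Y\wedge d\log z$ has divisor $-D_C$, and $(C,D_C)$ is log canonical. It is klt away from $D_C$, which supports an ample divisor, so $C$ is of Fano type.

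Apply (2) to the cone over some $D_j$, avoiding the vertex and the cone over the subset to be avoided, and project the resulting curve to $Y$. The contact orders of the projection are among the $e_j$. The pullback of $T_Y^{\log}$ has degree $0$ and receives a generically surjective map from the trivial pullback of $T_C^{\log}$, so it is trivial.
\end{proof}

\begin{corollary}\label{cap}
For every non-zero $r\in B(\NN)$ there is a tuple $\mathbf h$ with $\eta(r,\mathbf h)>0$.
\end{corollary}

\begin{proof}
Write $r=aq$ with $q$ primitive, and apply Lemma \ref{free}(2) to a model on which $q$ is a divisor $E$. Compose the curve with a degree $a$ cover of $\PP^1$ which is totally ramified over a point mapping to $E$. The result is still log free.
\end{proof}

For the next three propositions, fix points $p_1,\ldots,p_l$ in a cone of $\Sigma$ which form part of a basis of its lattice, and suppose that they span an additive cone $\sigma$. By Theorem \ref{kwy}(4), for all non-zero integral points $r_1,\ldots,r_k\in\sigma$ with $k\ge1$ and all tuples $\mathbf h$, we have
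\begin{equation}\label{additive}
\eta(r_1,\ldots,r_k,\mathbf h)=\eta(r_1+\cdots+r_k,\mathbf h),\qquad\eta(r_1,\ldots,r_k)=0.
\end{equation}
This is the only consequence of additivity that we use. Let $E_i$ be the prime divisor corresponding to $p_i$. Call an open subset $V$ of a model $Y$ \emph{adapted} if every component of $E=D_Y\cap V$ is one of the $E_i$. If $w\in B$ has a centre on $V$, we write $w(E_i)$ for its value on the $\QQ$-Cartier divisor $E_i\subset V$, and set $w(E_i)=0$ if $E_i$ does not appear on $V$.

The following proposition is the heart of the paper.

\begin{proposition}\label{bubble}
If $V$ is adapted and $q$ is plt over $V$, then $q=\sum_iq(E_i)p_i$.
\end{proposition}

\begin{proof}
We first construct a curve in $E_q$. Shrink $V$ around the generic point of the centre $Z$ of $q$, let $\mu:V^q\to V$ be the extraction, and let $\widetilde E=\sum_i\widetilde E_i$ be the strict transform of $E$. Then $K_{V^q}+E_q+\widetilde E\sim0$. As $V$ is klt we have $q(E)>0$, so $\widetilde E=\mu^*E-q(E)E_q$ is $\mu$-ample.

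The variety $E_q$ is normal, and adjunction gives a log canonical pair $(E_q,D_q)$ with $K_{E_q}+D_q\sim0$ and $D_q$ an integral divisor. Since $(V^q,E_q)$ is plt, this pair is klt away from $\widetilde E$, and $D_q$ is the reduced divisor $\widetilde E\cap E_q$. By the classification of plt surface pairs, $V^q$ is smooth at the codimension one points of $E_q\setminus D_q$. At a general point of a component of $D_q$, it is \'etale locally the product of a smooth variety with a cyclic quotient of $\Aff^2$, and $E_q$ and $\widetilde E$ are the images of the two axes. So after removing a closed subset which meets $E_q$ in codimension at least $2$ in $E_q$, the variety $V^q$ is the coarse space of a smooth Deligne-Mumford stack $\mathfrak V$ with snc boundary $\mathfrak E_q+\sum_i\mathfrak E_i$. Here $\mathfrak E_q$ is a root stack of $E_q$ along $D_q$. We also remove the closure of the codimension $2$ subset of $V^q\setminus E_q$ where it is not an open subset of a toric blowup of $X'$. This closure again meets $E_q$ in codimension at least $2$ in $E_q$.

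Let $F$ be a component of a general fibre of $E_q\to Z$. It has positive dimension, $D_q|_F$ is the support of an ample divisor, and its complement is klt. So $F$ is of Fano type. By Lemma \ref{free}(3), $F$ contains a log free curve which avoids the removed subsets, and whose contact orders are divisible by the orders of the root stack. This curve lifts to $\gamma:\PP^1\to\mathfrak E_q$. The pullbacks by $\gamma$ of the log tangent bundles of $\mathfrak E_q$ and $\mathfrak V$ are iterated extensions of trivial bundles, so they are trivial.

Suppose $\gamma$ meets $\mathfrak E_{i_j}$ with order $c_j$ at its $j$th contact point, for $1\le j\le k$. Put $r_j=c_jp_{i_j}$ and $r=r_1+\cdots+r_k$, and let $a=-\mathfrak E_q\cdot\gamma>0$. Since $\mu^*E_i\cdot\gamma=0$, we have $\mathfrak E_i\cdot\gamma=aq(E_i)$, and hence
\[r=a\sum_iq(E_i)p_i.\]
So we must show that $r=aq$.

Suppose not. By Corollary \ref{cap}, there is $\mathbf h$ with $\eta(aq,\mathbf h)>0$. We will contradict \eqref{additive} by proving
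\begin{equation}\label{excess}
\eta(r_1,\ldots,r_k,\mathbf h)\ge\eta(r,\mathbf h)+\eta(aq,\mathbf h).
\end{equation}
Let $(\lambda_1,\ldots,\lambda_k,\mathbf t,x)$ be a geometric generic point of $\Aff^k\times\Aff^{|\mathbf h|}\times U$, with values in a field $K$. The right side of \eqref{excess} counts the curves $f$ over $K$ of type $(r,\mathbf h)$ or $(aq,\mathbf h)$, with contact points $(0,\mathbf t)$ and $f(\infty)=x$. These are all distinct, because $r\ne aq$. The left side counts the curves of type $(r_1,\ldots,r_k,\mathbf h)$ over the algebraic closure of $K((s))$, with contact points $(s\lambda_1,\ldots,s\lambda_k,\mathbf t)$ and the same value at $\infty$. It is therefore enough to find, for each $f$, a curve of the second kind which reduces to $f$ modulo $s$ as a rational map.

If $f$ has type $(r,\mathbf h)$, apply Lemma \ref{lift} to $\cC=\PP^1$ and $\mathfrak Y=X'$. The required divisors specialize to $f^*D_i'$, because the $r_j$ lie in one cone of $\Sigma$ and have sum $r$.

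Now let $f$ have type $(aq,\mathbf h)$. Near $t=0$ we regard $f$ as a map to $\mathfrak V$. It meets $\mathfrak E_q$ with order $a$, at a point $f(0)$ which lies over the generic point of $E_q$ and is algebraic over $\CC(\mathbf t,x)$. So $(\lambda,f(0))$ is a generic point of $\Aff^k\times E_q$. As $\gamma$ is log free in $\mathfrak E_q$, we may replace it by a deformation over $K$ with contact points $\lambda_1,\ldots,\lambda_k$ and $\gamma(\infty)=f(0)$.

Let $\mathfrak Y$ be the stack obtained by gluing $X'$ and $\mathfrak V$ along the interior of $\mathfrak V$, which is an open subset of $U$. Let $\cC$ be the blowup of $\PP^1\times\Spec K[[s]]$ at $t=s=0$, and $C_\gamma$ its exceptional curve, with coordinate $t/s$. Then $f$ and $\gamma$ define a map $f_0:\cC_0\to\mathfrak Y$ with $f_0^*T^{\log}$ trivial. We prescribe the pullbacks of the boundary components of $\mathfrak Y$ as follows:
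\[\mathfrak E_q\mapsto aC_\gamma,\qquad\mathfrak E_i\mapsto\sum_{i_j=i}c_j\{t/s=\lambda_j\},\qquad D_i'\mapsto\sum_jh_j(D_i')\{t=t_j\}.\]
For $\mathfrak E_i$ and $D_i'$, the hypothesis of Lemma \ref{lift} is an equality of divisors on $\cC_0$, which holds by construction. For $\mathfrak E_q$, the two sections have the same divisor on the domain of $f$, which gives an isomorphism there. It extends over $C_\gamma$, where both line bundles have degree $-a$ and both sections vanish.

So $f_0$ extends to the formal completion of $\cC$, taking the value $x$ at $\infty$. Every $g\in\cO(U)$ has poles of finite order along the boundary of $\mathfrak Y$. Its pullback is thus a formal section of a line bundle on $\cC$, and is algebraic by the Grothendieck existence theorem. We obtain a curve in $X'$ over $K((s))$ which reduces to $f$. It has type $(r_1,\ldots,r_k,\mathbf h)$, since it does not meet $\mathfrak E_q$ and $\mathfrak V\setminus\mathfrak E_q$ is open in a toric blowup of $X'$. This proves \eqref{excess}.
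\end{proof}

It follows that an adapted open set sees only faces of $\sigma$:

\begin{proposition}\label{centres}
If $V$ is adapted and $w\in B$ has a centre on $V$, then $w=\sum_iw(E_i)p_i$.
\end{proposition}

\begin{proof}
We may assume that the centre $Z$ of $w$ has codimension at least $2$. Let $I$ be the set of indices $i$ with $Z\subset E_i$, and let $Z'\supset Z$ be an irreducible component of $\bigcap_{i\in I}E_i$. The $E_i$ are $\QQ$-Cartier and $(V,E)$ is log canonical. So by \cite[Theorem 18.22]{Kol92} and \cite[Proposition 34]{dFKX}, $Z'$ has codimension $|I|$, and at its generic point $(V,E)$ is an abelian quotient of an snc pair. The lc places with centre $Z'$ therefore form an open simplicial cone, on which the values on the $E_i$, $i\in I$, are coordinates. If $|I|\ge2$, its primitive integral points are extracted by weighted blowups, so they are plt over $V$. By Proposition \ref{bubble} and continuity, the place with coordinates $(w_i)_{i\in I}$ is $\sum_{i\in I}w_ip_i$. This also holds trivially if $|I|=1$.

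It remains to show that $Z=Z'$. By Lemma \ref{plt}, $Z$ is the centre of a point $q$ which is plt over $V$. By Proposition \ref{bubble}, $q=\sum_{i\in I}q(E_i)p_i$, and all these coefficients are positive. We have just seen that such a point has centre $Z'$.
\end{proof}

We can now construct functions on $U$.

\begin{proposition}\label{functions}
Let $A=\{g\in\cO(U)\mid p_i(g)\ge0\text{ for all }i\}$.
\begin{enumerate}
\item A point of $B$ which is non-negative on $A$ lies in $\sigma$.
\item For any integers $a_1,\ldots,a_l$, there are $k>0$ and $g\in\cO(U)$ such that $w(g)=k\sum_ia_iw_i$ for all $w=\sum_iw_ip_i\in\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y\to X$ be a model on which all $E_i$ appear, and write $D_Y=E+G$. Then $A=\cO(Y\setminus G)$. Run the $G$-MMP. It contracts only components of $G$, and ends with a model $Y'$ on which $G$ is semiample. Let $Y'\to\overline S$ be the contraction defined by $G$. Then $S=\Spec A$ is open in $\overline S$, and its preimage is $Y'\setminus G$.

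Next run the MMP over $\overline S$ for $L=-\sum_ia_iE_i$, and let $Y''$ be the output. Suppose $Y''$ is a Mori fibre space over $\overline S$. A general fibre is disjoint from $G$, so Lemma \ref{free}(1) gives a log free curve all of whose contact orders are among the $p_i$. This contradicts the second equation in \eqref{additive}. Hence $L$ is semiample over $\overline S$.

The open set $V=Y''\setminus G$ is adapted and projective over $S$. A point of $B$ which is non-negative on $A$ has a centre on $V$, so (1) follows from Proposition \ref{centres}.

For (2), fix $w=\sum_iw_ip_i$ with all $w_i>0$. It is non-negative on $A$ by concavity, so it has a centre on $V$, and $w(E_i)=w_i$ by Proposition \ref{centres}. As $S$ is affine, some multiple $kL$ is Cartier and globally generated on $V$. Its sections are the same as on $Y\setminus G$, namely the functions $g\in\cO(U)$ with $p_i(g)\ge ka_i$ for all $i$. Choose a section $g$ which generates at the centre of $w$. There $\ddiv g=k\sum_ia_iE_i$, so $w(g)=k\sum_ia_iw_i$. The difference of the two sides is a non-negative concave function on $\sigma$ which vanishes at an interior point, so it vanishes identically.
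\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm2}]
Recall that the origin is interior to $\NO_v(D)$ exactly when $v$ is toric. If $v$ is toric, it is interior to an additive cone by Proposition \ref{chart}. Conversely, suppose $v$ is interior to an additive cone. Since $v$ is generic, we may shrink this cone so that it is spanned by a basis of $N$. By Proposition \ref{functions}(2), the monoid $m_v(\cO(U)\setminus0)$ contains a positive multiple of every element of $M$. So $v$ is toric.

Statements (1)--(3) are Propositions \ref{chart} and \ref{polytope}. For smooth $X$, the regularized quantum periods are the naive counts giving the $\vartheta_0$ coefficients of the powers of $W$, by \cite[Theorem 1.1]{Joh25} and \cite[Theorem 1.1]{Joh24}. They are therefore the constant terms of these powers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm1}]
Given a toric degeneration with fan polytope $P$, Lemma \ref{degtoval} gives a toric point $v$ with $\NO_v(D)\cong P^\vee$. The theta functions of a basis of $N$ inside the cone of Proposition \ref{chart} form a seed. In this seed the Newton polytope of $W$ is isomorphic to $P$, by Proposition \ref{polytope}. This proves (1)$\Rightarrow$(2). The implication (2)$\Rightarrow$(3) is Lemma \ref{seedadd}, and (3)$\Rightarrow$(1) follows from Theorem \ref{mthm2}.

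Finally, let $x_1,\ldots,x_n$ be any seed, and let $v$ be a generic interior point of the cone from Lemma \ref{seedadd}. For $p$ on a ray close to $v$, the function $\vartheta_p$ is a multiple of a monomial involving every $x_i$. So $\CC[x_1^{\pm1},\ldots,x_n^{\pm1}]=R[\vartheta_p^{-1}]$ is the chart of Theorem \ref{mthm2}, and the Newton polytope of $W$ in this seed is the fan polytope of $\cX_p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mcor}]
A toric degeneration of a pair $(X,D)$ is a special test configuration of $X$, which gives one implication. Conversely, let $\cX$ be special with $X_0$ toric. Maximal tori of $\operatorname{Aut}(X_0)$ are conjugate, so we may choose the toric structure so that $\Gm$ acts through the dense torus. By \eqref{basechange}, the toric boundary lifts to an invariant anticanonical divisor $\cD$, which is the closure of $D\times\Gm$ for some $D\in|-K_X|$. By inversion of adjunction and equivariance, $(\cX,\cD+X_0)$ is log canonical. Hence $(X,D)$ is log canonical and $D$ is reduced.

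The first paragraph of the proof of Lemma \ref{degtoval} shows that $(\cX,\cD+X_0)$ is crepant birational to $(X\times\Aff^1,D\times\Aff^1+X\times0)$. On a dlt modification of the former, the strict transform of $X_0$ is a crepant dlt model of a toric pair, so it has a zero dimensional stratum. Thus $B\times\RR_{\ge0}$ has dimension $n+1$, and $(X,D)$ is a maximal Fano pair. Theorem \ref{mthm1} now applies.
\end{proof}

\section{Special degenerations and the Gross-Siebert algebra}

Proposition \ref{functions} holds for additive cones of any dimension. For rays, it combines with the description of special valuations as maximal elements of $B$, due to Liu \cite{Liu}, whose divisorial case we reprove below.

\begin{proof}[Proof of Theorem \ref{mthm3}]
By Lemma \ref{tc}, the lc places of $(\cX_p,X_0)$ are the points $(w,c)\in B\times\RR_{\ge0}$ with $w(g)\ge cp(g)$ for all non-zero $g\in\cO(U)$. If $c=0$, then $w$ has a centre on $U$, so $w=0$. Hence $\cX_p$ is special if and only if $p$ is \emph{maximal}, meaning that $p$ is the only $w\in B$ with $w\ge p$ on $\cO(U)$.

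Suppose $p$ is maximal. If $N_{p,kp}^r\ne0$, then $r\ge(k+1)p$ on $\cO(U)$ by Theorem \ref{kwy}(2), so $r=(k+1)p$. By Theorem \ref{kwy}(3), $\vartheta_p\vartheta_{kp}=\vartheta_{(k+1)p}$.

Conversely, suppose the ray through $p$ is additive, and let $w\ge p$ on $\cO(U)$. By Proposition \ref{functions}(1), $w=cp$ for some $c\ge0$. By Proposition \ref{functions}(2), $p$ takes both positive and negative values on $\cO(U)$. So $c=1$.
\end{proof}

Finally, let $R^{GS}$ be the algebra of \cite{GS} for $(X',D')$, with curve classes set to $1$. This specialization is defined because $D'$ supports an ample divisor. It has the same basis as $R$, and satisfies Theorem \ref{kwy}(4) by \cite[Theorem 1.1]{Joh24}. The two constructions cannot be told apart by our main theorem:

\begin{proposition}
The pair $(X,D)$ has a toric degeneration if and only if $B$ contains an $n$-dimensional cone which is additive for $R^{GS}$. In this case $R^{GS}=R$.
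\end{proposition}

\begin{proof}
Additivity for $R^{GS}$ implies \eqref{additive}. So Proposition \ref{functions} gives a toric point, and Proposition \ref{polytope} gives a toric degeneration.

Conversely, given a toric degeneration, take $\sigma$ and $R\subset\CC[N]$ as in Proposition \ref{chart}. We show that $R^{GS}=R$. The $\vartheta_0$ coefficients of products of two or three theta functions agree in the two algebras. As observed in \cite{Joh24}, it therefore suffices to show that the pairing given by the constant term is non-degenerate on $R$.

Suppose $h\ne0$ lies in its kernel. Then for every $d$, no exponent of $hW^d$ lies in $-\sigma$. Write $W=\sum_uc_ux^u$. A point $\xi\in\RR_{>0}^n$ defines a probability distribution $u\mapsto c_u\xi^u/W(\xi)$, and taking the mean is a diffeomorphism from $\RR_{>0}^n$ onto the interior of the Newton polytope. This interior contains the origin by Proposition \ref{polytope}. So we can choose $\xi$ with $h(\xi)\ne0$ and mean in the open cone $-\sigma$. By the law of large numbers, the terms of $W(\xi)^d$ with exponents outside any fixed translate of $-\sigma$ have sum $o(W(\xi)^d)$. Hence $h(\xi)W(\xi)^d=o(W(\xi)^d)$, a contradiction.
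\end{proof}

\end{document}
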